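\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amscd}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{exm}[equation]{Example}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Spc}{\mathcal{S}\mathrm{pc}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sm}{\mathcal{S}\mathrm{m}}
\newcommand{\PSh}{\mathcal{P}}
\newcommand{\FFree}{\mathrm{FFree}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Mod}{\mathrm{Mod}}
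\newcommand{\Simp}{\mathrm{Simp}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator*{\colim}{colim}

\title{One $\P^1$-loop suffices for strict commutativity at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over an $\F_p$-scheme the $\P^1$-loop space of an arbitrary pointed motivic space is, $p$-locally and functorially, a strictly commutative group. Bachmann proved this for infinite $\P^1$-loop spaces. No smaller sphere has this property, and neither has $\P^p$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
In topology a loop space need not be commutative in any sense, and even an infinite loop space is rarely a product of Eilenberg--MacLane spaces. Bachmann \cite{B} discovered that motivic spectra over an $\F_p$-scheme behave differently at the prime $p$: their $p$-local sections always form $H\Z$-modules. His proof uses the coherent finite \'etale transfers carried by an infinite $\P^1$-loop space.

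We show that the phenomenon is already present unstably. A single $\P^1$-delooping is enough, and nothing has to be assumed about that delooping.

\subsection{Main result}
For a semiring $R$ let $\FFree_R$ be the category of finitely generated free $R$-modules. As in \cite{B}, a \emph{strictly commutative monoid} is a finite product preserving functor from $\FFree_\NN\simeq\FFree_\NN^\op$ to spaces. The grouplike ones are the connective $H\Z$-modules.

Let $\Spc(S)_*$ be the $\infty$-category of pointed motivic spaces over $S$. Since $\P^1\simeq S^1\wedge\Gm$, the space $\Map_*(\P^1,X)$ is a group. Its classifying space is the base point component of $\Map_*(\Gm,X)$. Call $X$ \emph{$p$-local} if the $n$-th power map of $\Omega X$ is an equivalence for all $n$ prime to $p$. These objects form an accessible localization $\Spc(S)_{*,(p)}$ of $\Spc(S)_*$.

\begin{thm}[see Theorem \ref{thm:main} and Corollary \ref{cor:main}]\label{thm:intro}
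Let $S$ be an $\F_p$-scheme.
\begin{enumerate}
\item For every $X\in\Spc(S)_*$ the space $B\Map_*(\P^1,X)$ is nilpotent. There are a connective $H\Z_{(p)}$-module $M(X)$ and an equivalence of pointed spaces
\[ (B\Map_*(\P^1,X))_{(p)}\simeq\Omega^\infty\Sigma M(X), \]
both functorial in $X$.
\item The functor $\Fin_*\to\Spc(S)_{*,(p)}$, $I\mapsto(\P^1\wedge I)_{(p)}$, factors through a finite coproduct preserving functor $\FFree_{\Z_{(p)}}\to\Spc(S)_{*,(p)}$.
\end{enumerate}
\end{thm}

In (1) the space $X$ need not be connected, nilpotent, cellular or $p$-local. Stabilizing (2) gives back the symmetric monoidal factorization of \cite[Theorem 1.1]{B}; see Proposition \ref{prop:stable}.

\begin{exm}
The object $\Sigma^\infty_{S^1}(\Gm)_{(p)}$ of the $S^1$-stable category $\SH^{S^1}(S)$ is an $H\Z_{(p)}$-module. Hence so is the spectrum $(\Omega_{\Gm}E)(S)$, for every $p$-local motivic $S^1$-spectrum $E$. For $E(S)$ itself this is false \cite[\S6.1]{B}.
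\end{exm}

\begin{exm}
Let $\alpha\in\pi_n(S^m)$ with $n>m\ge2$. Then $\alpha\wedge\Gm\in[S^n\wedge\Gm,S^m\wedge\Gm]$ has finite order prime to $p$, already in $\Spc(S)_*$. Indeed, composition with $\alpha$ is zero on the homotopy groups of an $H\Z$-module.
\end{exm}

\begin{exm}
For a pointed space $K$, the $p$-local motivic homotopy type of $\P^1\wedge K$ depends only on the groups $\tilde H_*(K;\Z_{(p)})$, by Corollary \ref{cor:main}. For instance, the topological space $\mathbb{CP}^n$ satisfies $\P^1\wedge\mathbb{CP}^n\simeq\bigvee_{i=1}^n\P^1\wedge S^{2i}$ in $\Spc(S)_{*,(p)}$.
\end{exm}

The theorem is sharp in the following three senses.

\begin{thm}[see \S\ref{sub:sharp}]\label{thm:sharp}\hfill
\begin{enumerate}
\item The functor $\Map_*(S^a\wedge\Gm^{\wedge b},-)$ on $\Spc(\F_p)_{*,(p)}$ lifts to $H\Z$-modules if and only if $a\ge1$ and $b\ge1$.
\item For all $n\ge0$ and $q\ge1$ there is $X\in\Spc(\F_p)_{*,(p)}$ such that $\Map_*(S^n\wedge(\P^p)^{\wedge q},X)$ does not underlie an $H\Z$-module. Moreover, for no $q$ is the category of $p$-local $q$-effective $S^1$-spectra over $\F_p$ linear over $H\Z$.
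\item If a scheme $S$ has a point of characteristic $\ne p$, then there is $X\in\Spc(S)_{*,(p)}$ such that $\Map_*((\P^1)^{\wedge q},X)$ underlies an $H\Z$-module for no $q$.
\end{enumerate}
\end{thm}

\subsection{Background}
The stable picture is now understood. Bachmann and Hopkins \cite{BH} have proved the Hopkins--Morel equivalence at the characteristic and computed the $p$-complete stable stems of fields of characteristic $p$. In particular the endomorphism ring of the $p$-complete sphere over $\F_p$ is $H\Z_p$, which explains the result of \cite{B}. They also compute the motivic homology of $\P^1$-loop spaces of certain cellular spaces. These results do not address the loop space of a general motivic space. For Theorem \ref{thm:intro} the universal examples are the wedges $\P^1\vee\dots\vee\P^1$, which have no transfers and are not simply connected.

The closest precursor of our method is due to Levine \cite[Corollary 8.5]{L10}. For an $S^1$-spectrum $E$, he constructs transfers on the homotopy sheaves of the zeroth slice of $\Omega_{\P^1}E$. Theorem \ref{thm:bir} below is a coherent and unstable statement in the same spirit.

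Several other ideas are borrowed. Rationality of spaces of finite subschemes is used by Bachmann and Elmanto \cite{BE} to compute a birational localization. Our collapse maps are those of Voevodsky's framed correspondences. The treatment of labelled configurations is modelled on Segal \cite{Seg} and on the contractibility of spaces of rational maps \cite{Gai}. The use of Frobenius in Lemma \ref{lem:frob} follows the proof that higher $K$-groups of perfect rings are uniquely $p$-divisible \cite{Hil}. Lemma \ref{lem:weights} is a weight argument in the manner of Sullivan \cite[\S12]{Sul}. Part (3) of Theorem \ref{thm:sharp} is well known.

\subsection{Why does one loop suffice?}
A point of $\Omega_{\P^1}X$ is a section of $X$ over $\A^1$ supported at the origin. Sections with disjoint finite supports can be added. To multiply a section by $a\in\NN$, translate it by each of the roots of a generic monic polynomial of degree $a$, and add the translates. Monic polynomials form a commutative semiring. So these operations satisfy the axioms of a commutative monoid on the nose, wherever they are defined. They are defined on dense open subsets of affine spaces, and such parameter spaces become contractible once dense open immersions are inverted. Hence the birational localization of $\Omega_{\P^1}X$ is strictly commutative, over any field.

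The characteristic enters in a second step. Birational localization kills objects of the form $\Gm\wedge V_+$. Frobenius is divisible by $p$ on such an object, but acts as the identity on its $\F_p$-points. Thus birational localization does not change $\F_p$-points modulo $p$. Finally, Frobenius weights take care of the rational part.

\subsection{Organization}
Formal properties of birational localization are collected in \S\ref{sec:bir}. The two steps above are carried out in \S\ref{sec:conf} and \S\ref{sec:frob}, and combined in \S\ref{sec:main}. The comparison with \cite{B} and the proof of Theorem \ref{thm:sharp} are in \S\ref{sec:compl}.

\subsection{Notation and conventions}
We write $\Sm_k$ for the category of smooth separated $k$-schemes of finite type and $\PSh(\Sm_k)$ for presheaves of spaces. Sheaves are Nisnevich sheaves. Undecorated $\Sigma$ and $\Omega$ refer to $S^1$, while $\Omega_{\Gm}$ and $\Omega_{\P^1}=\Omega\Omega_{\Gm}$ are internal mapping objects. The category $\SH^{S^1}(k)(q)$ of $q$-effective $S^1$-spectra is the localizing subcategory generated by the $\Sigma^\infty_{S^1}\Gm^{\wedge q}\wedge V_+$ with $V\in\Sm_k$.

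We use Morel's theorems over a perfect field: $\ul\pi_1$ of a pointed motivic space is strongly $\A^1$-invariant, the higher homotopy sheaves are strictly $\A^1$-invariant, and an abelian strongly $\A^1$-invariant sheaf is strictly $\A^1$-invariant. See \cite[Theorems 5.46 and 6.1]{Mor}, and \cite{B24} for an account which includes finite fields.

\section{Birational localization}\label{sec:bir}
Let $k$ be a field. Call a presheaf on $\Sm_k$ \emph{birational} if it takes finite disjoint unions to products and inverts dense open immersions and the projections $\A^1_U\to U$. Let $L:\PSh(\Sm_k)\to\PSh(\Sm_k)$ be the localization onto the birational presheaves.

\begin{lem}\label{lem:L}\hfill
\begin{enumerate}
\item Birational presheaves are motivic spaces. They are closed under sectionwise limits, sifted colimits and truncations.
\item $L$ inverts Nisnevich-local equivalences and preserves finite products and sifted colimits.
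\item If a group object $G$ acts on $P$, then $L(P_{hG})\simeq(LP)_{hLG}$. The orbits on the left may be formed in sheaves or in presheaves, and those on the right are formed sectionwise. In particular $LBG\simeq BLG$.
\item If a map of sheaves is an equivalence on $n$-truncations, then it is inverted by $\tau_{\le n}L$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Consider a Nisnevich square over a connected smooth scheme. Either both of its open immersions are dense, or their sources are empty and the \'etale map is an isomorphism. In each case a birational presheaf makes the square cartesian. The closure properties are clear.

(2) The generating $L$-equivalences are stable under products with smooth schemes, so $L$ preserves finite products. The rest follows from (1).

(3) Apply (2) to the bar construction $|P\times G^\bullet|$.

(4) By (1), $\tau_{\le n}L$ is the localization onto $n$-truncated birational presheaves, and these are $n$-truncated sheaves.
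\end{proof}

Call a subobject $O\subset P\times\A^N$ \emph{generic over $P$} if its pullback along every map $U\to P$ with $U\in\Sm_k$ is an open subscheme of $\A^N_U$ meeting every fiber over $U$.

\begin{lem}\label{lem:generic}
If $O$ is generic over $P$, then $O\to P$ is an $L$-equivalence. In particular any two of its sections are homotopic after applying $L$.
\end{lem}
\begin{proof}
Colimits of presheaves are universal. So the map is a colimit of maps $O_U\subset\A^N_U\to U$ with $O_U$ dense open.
\end{proof}

\section{Configurations on the affine line}\label{sec:conf}
In this section $k$ is any field and $X\in\Spc(k)_*$. Our aim is the following.

\begin{thm}\label{thm:bir}
There are a presheaf of connective $H\Z$-modules $\Psi(X)$ and an equivalence of pointed presheaves $LB\Omega_{\P^1}X\simeq\Omega^\infty\Sigma\Psi(X)$, both functorial in $X$.
\end{thm}

\subsection{Sections with supports}
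A \emph{support} over $U\in\Sm_k$ is a closed subset $W\subset\A^1_U$ disjoint from the section $1_U$. It is \emph{finite} if its reduced subscheme is finite over $U$. Every support has finite fibers. For any closed $W\subset\A^1_U$ put
\[ \Th(W)=\A^1_U/(\A^1_U\setminus W),\qquad X_W=\Map_*(\Th(W),X). \]
Then $\Th(W)$ is a pointed sheaf of sets on $\Sm_k$. Its stalk at a henselian local ring $R$ consists of the base point and the pairs $(u,v)\in U(R)\times R$ which send the closed point into $W$. The space $X_W$ is covariant for inclusions of supports and contravariant in $U$. For disjoint supports we have $X_{W\sqcup W'}\simeq X_W\times X_{W'}$.

Define pointed presheaves
\[ P(U)=\coprod_WX_W,\qquad C(U)=\coprod_ZX_Z,\qquad Y(U)=\colim_Z\Map_*((\A^1_U\setminus Z)/1_U,X). \]
Here $W$ runs through all supports and $Z$ through the filtered poset of finite supports. The base points of $P$ and $C$ are given by the empty support. The cofiber sequences
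\begin{equation}\label{eq:cof}
(\A^1_U\setminus Z)/1_U\to\A^1_U/1_U\to\Th(Z)
\end{equation}
have motivically contractible middle terms, so $\Omega Y\simeq\colim_ZX_Z$. The support $Z=0_U$ gives a map $\Omega_{\Gm}X\to Y$, whose loop map factors as
\begin{equation}\label{eq:two}
\Omega_{\P^1}X\to C\to\Omega Y.
\end{equation}

\begin{rmk}\label{rmk:coh}
These presheaves, and their variants below, have the form $U\mapsto\coprod_{z\in\mathcal Z(U)}\Map_*(K_z,X)$. Here $\mathcal Z$ is a presheaf of sets, and $K$ is a functor from $(\Sm_k)_{/\mathcal Z}$ to (pro-objects of) pointed sheaves of sets. Such pairs $(\mathcal Z,K)$ form a $1$-category: a morphism is a map $f:\mathcal Z\to\mathcal Z'$ together with natural maps $K'_{f(z)}\to K_z$. All our diagrams of such presheaves come from this $1$-category. They are therefore coherent, and functorial in $X$, as soon as they commute there. This can be checked on stalks.
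\end{rmk}

\begin{lem}\label{lem:scan}
We have $LP\simeq*$, and both maps in \eqref{eq:two} are $L$-equivalences.
\end{lem}
\begin{proof}
For a finite nonempty set $A\subset k$, define $P_A$ like $P$, using closed subsets disjoint from $A\times U$. Thus $P=P_{\{1\}}$. Choose $a\in A$ and let $m_t(v)=a+t(v-a)$. Let $O\subset P_A\times\A^1$ consist of the triples $(W,s,t)$ such that $m_t(A)$ misses $W$. This condition is open and holds for $t=0,1$, so $O$ is generic over $P_A$. The map
\[ O\to P_A,\qquad(W,s,t)\mapsto(m_t^{-1}W,m_t^*s), \]
is the identity at $t=1$ and constant at $t=0$. Lemma \ref{lem:generic} gives $LP_A\simeq*$.

For finite supports $Z\subset Z'$ over $U$, put
\[ h(Z,Z')=(Z\times\A^1)\cup(Z'\times\{1\}). \]
This is a finite support over $U\times\A^1$. It contains the pullback of $Z$, and restricts to $Z$ at $0$ and to $Z'$ at $1$. Taking $Z'=Z\cup0_U$, we obtain an $\A^1$-deformation retraction of $C$ onto the part $C_0$ where $Z\supset0_U$.

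Suppose $Z\supset0_U$. Then $\Th(Z)=\P^1_U/(\P^1_U\setminus Z)$ is the pushout of
\[ \P^1_U/\infty_U\longleftarrow(\P^1_U\setminus0_U)/\infty_U\longrightarrow(\P^1_U\setminus0_U)/(\P^1_U\setminus Z), \]
and the middle term is motivically contractible. In the coordinate $1/v$ on $\P^1\setminus0$, the sets $Z\setminus0_U$ are exactly the closed subsets of $\A^1_U$ missing $0_U$ and $1_U$. Hence $C_0\simeq\Omega_{\P^1}X\times P_{\{0,1\}}$. The projection to the first factor is an $L$-equivalence, and its composite with $\Omega_{\P^1}X\to C_0$ is an equivalence. This settles the first map in \eqref{eq:two}.

For the second, write $\colim_ZX_Z$ as the realization of $[n]\mapsto\coprod_{Z_0\subset\dots\subset Z_n}X_{Z_0}$. The supports $h(Z_0,Z_i)$ define an $\A^1$-deformation retraction of the $n$-th term onto the constant chains. So after applying $L$ this simplicial object is constant with value $LC$.
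\end{proof}

\subsection{The strict structure}
Let $D(U)=\coprod_{a\ge0}\A^a(U)$, where we view $\A^a(U)$ as the set of monic polynomials of degree $a$ over $\mathcal O(U)$. Define the \emph{sum} of two polynomials by taking the union of their multisets of roots. Define their \emph{product} to be the polynomial with roots $e+e'$, where $e$ and $e'$ run through the roots of the two factors. By the theorem on symmetric functions these are morphisms $\A^a\times\A^b\to\A^{a+b}$ and $\A^a\times\A^b\to\A^{ab}$. They make $D$ a presheaf of commutative semirings. Its zero has no roots, its unit has the single root $0$, and $\deg:D\to\NN$ is a homomorphism.

Let $Z=(Z_1,\dots,Z_m)$ be finite supports over $U$, and let $E=(E_{ji})$ be an $n\times m$ matrix over $D(U)$. For a geometric point $u$ of $U$ and an index $j$, consider the family of sums
\[ e+z\qquad(1\le i\le m,\quad e\text{ a root of }E_{ji}(u),\quad z\in(Z_i)_u), \]
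the roots being listed with multiplicity. Call $E$ \emph{admissible for $Z$} if, for all $u$ and $j$, these sums are pairwise distinct and different from $1$. In that case they form the fibers of a finite support $(EZ)_j$. Namely, identifying $E_{ji}$ with its zero scheme, $(EZ)_j$ is the image of the addition map $\coprod_iE_{ji}\times_UZ_i\to\A^1_U$.

\begin{lem}\label{lem:collapse}\hfill
\begin{enumerate}
\item Admissibility is an open condition on $U$. Over an algebraically closed field, every $Z$ has admissible matrices with any prescribed degrees.
\item If $E$ is admissible for $Z$, there are maps $c_E:\Th((EZ)_j)\to\bigvee_i\Th(Z_i)$, natural in $U$. On stalks they are given by $(u,v)\mapsto(u,v-e)\in\Th(Z_i)(R)$. Here $(i,e)$ is the unique pair such that $e\in R$ is a root of $u^*E_{ji}$ and $(u,v-e)$ sends the closed point into $Z_i$.
\item Identity matrices are admissible and give identity maps. If $E$ is admissible for $Z$ and $E'$ is admissible for $EZ$, then $E'E$ is admissible for $Z$, $(E'E)Z=E'(EZ)$, and $c_{E'E}=c_Ec_{E'}$.
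\end{enumerate}
\end{lem}
\begin{proof}
(1) After a finite flat surjective base change, all the $E_{ji}$ split into linear factors. The condition then says that certain closed subsets, finite over the base, are disjoint. So the locus where it fails is closed, and so is the image of that locus in $U$. For existence, choose the roots one at a time, each time avoiding finitely many values.

(2) Let $E_{ji}^\circ$ be the \'etale locus of $E_{ji}\to U$. Addition is a separated \'etale map
\[ \mu:V=\coprod_iE_{ji}^\circ\times_U\A^1_U\to\A^1_U. \]
Give the $Z_i$ and $W=(EZ)_j$ their reduced structures. By admissibility, the roots of $E_{ji}$ are simple wherever $Z_i$ has a nonempty fiber. So $\tilde Z=\coprod_iE_{ji}\times_UZ_i$ is a reduced closed subscheme of $V$. The map $\tilde Z\to\A^1_U$ is finite, unramified and injective on geometric points, hence a closed immersion. Thus $\tilde Z\cong W$, and $\tilde Z$ is open and closed in $\mu^{-1}(W)$.

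Removing the rest of $\mu^{-1}(W)$ from $V$ gives an \'etale neighborhood $V'$ of $W$. By excision $\Th(W)\cong V'/(V'\setminus\tilde Z)$. The second projection maps this to $\bigvee_i\Th(Z_i)$. The description on stalks follows from Hensel's lemma, and it implies naturality.

(3) The sums attached to $(E'E,Z)$ and those attached to $(E',EZ)$ form the same family $e'+e+z$. On stalks both collapse maps are $v\mapsto v-e'-e$.
\end{proof}

For a small category $\mathcal C$, let $\Simp(\mathcal C)$ have as objects the chains $\sigma:[r]\to\mathcal C$, with a morphism $\sigma\to\sigma\theta$ for every $\theta:[r']\to[r]$. The functor $\Simp(\mathcal C)\to\mathcal C$, $\sigma\mapsto\sigma(0)$, is the $\infty$-categorical localization at the morphisms with $\theta(0)=0$. This is the dual of the standard statement on last vertex maps; see \cite{Ste} or \cite[Proposition 7.3.15]{Cis}.

\begin{prop}\label{prop:strict}
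$LC$ underlies a presheaf of strictly commutative monoids $\Psi$, functorially in $X$.
\end{prop}
\begin{proof}
Let $\sigma=(\NN^{m_0}\xrightarrow{A_1}\cdots\xrightarrow{A_r}\NN^{m_r})$ be a chain in $\FFree_\NN$. Put
\[ C_\sigma(U)=\coprod_{(Z,E_1,\dots,E_r)}\ \prod_{i=1}^{m_0}X_{Z_i}. \]
Here $Z$ is an $m_0$-tuple of finite supports, and $E_l$ is a matrix over $D(U)$ with $\deg E_l=A_l$ which is admissible for $E_{l-1}\cdots E_1Z$. By Lemma \ref{lem:collapse}(2,3), $\sigma\mapsto C_\sigma$ is a functor on $\Simp(\FFree_\NN)$. Inner faces multiply matrices, the last face forgets $E_r$, and degeneracies insert identities. The zeroth face replaces $Z$ by $E_1Z$ and applies $c_{E_1}^*$.

The matrices with the given degrees form an affine space $\A^N$. By Lemma \ref{lem:collapse}(1), $C_\sigma\subset C^{m_0}\times\A^N$ is generic over $C^{m_0}$. Hence $LC_\sigma\simeq(LC)^{m_0}$. Morphisms with $\theta(0)=0$ commute with the projections to $C^{m_0}$, so $\sigma\mapsto LC_\sigma$ inverts them. It therefore descends to a functor $\Psi$ on $\FFree_\NN$ with $\Psi(\NN^m)\simeq(LC)^m$.

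The $i$-th projection $\NN^m\to\NN$ lifts to the $i$-th standard row vector over $D$. This row vector is admissible for every $Z$ and induces the $i$-th projection $C^m\to C$. So $\Psi$ preserves finite products.
\end{proof}

\subsection{Delooping}
It remains to identify the addition of $\Psi$ with the loop sum of $\Omega_{\P^1}X$.

\begin{proof}[Proof of Theorem \ref{thm:bir}]
Let $C^{(n)}\subset C^n$ and $P^{(n)}\subset P\times C^n$ be the parts where the supports $Z_1,\dots,Z_n$, respectively $W,Z_1,\dots,Z_n$, are pairwise disjoint. Disjoint union makes $C$ a partial monoid acting on $P$, and $C^{(\bullet)}$ and $P^{(\bullet)}$ are the corresponding simplicial bar constructions. In $P^{(\bullet)}$, the face $d_0$ merges $Z_1$ into $W$ and the last face forgets $Z_n$. Forgetting $W$ gives a map $P^{(\bullet)}\to C^{(\bullet)}$.

\emph{Step 1: the inclusions $P^{(n)}\subset P\times C^n$ and $C^{(n)}\subset C^n$ are $L$-equivalences.}
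Let $O\subset P^{(n)}\times\A^n$ be the locus where each translate $Z_i+e_i$ misses $1_U$. It contains the zero section and is generic over $P^{(n)}$. Translate the $i$-th support and its section by $e_i$. This identifies $O$ with the locus $O'\subset P\times C^n\times\A^n$ where $1_U$, $W$ and the $Z_i-e_i$ are pairwise disjoint. The latter is an open condition because the $Z_i$ are finite. It has solutions in every geometric fiber because $W$ has finite fibers. So $O'$ is generic over $P\times C^n$. The inclusion is the composite
\[ P^{(n)}\xrightarrow{0}O\cong O'\to P\times C^n, \]
and Lemma \ref{lem:generic} applies. For $C^{(n)}$, omit $W$.

\emph{Step 2: $L|P^{(\bullet)}|\simeq L|C^{(\bullet)}|\simeq B\Psi$.}
The first equivalence follows from Step 1 and $LP\simeq*$. Let $\beta:\Delta^\op\to\FFree_\NN$, $[n]\mapsto\NN^n$, be the functor defining the bar construction, so that $B\Psi=|\Psi\beta|$. Its matrices have entries $0$ and $1$. Viewed over $D$, they are admissible for disjoint tuples and induce the simplicial operators of $C^{(\bullet)}$. For a chain $\sigma$ in $\Delta^\op$ starting at $[n]$ we thus get a map $C^{(n)}\to C_{\beta\sigma}$, natural in $\sigma\in\Simp(\Delta^\op)$. After applying $L$, these descend to a simplicial map $LC^{(\bullet)}\to\Psi\beta$. It is an equivalence by Step 1.

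\emph{Step 3: a map to $B\Omega Y$.}
A point of $P^{(n)}(U)$ is a pointed map $\Th(W\sqcup Z_1\sqcup\dots\sqcup Z_n)\to X$. Composing with the quotient map from $\A^1_U/1_U$ gives a point of $Y(U)$. Degeneracies and all faces but the last do not change this composite. The last face does not change its restriction to $\A^1_U\setminus Z_n$. By Remark \ref{rmk:coh} we obtain an augmentation $P^{(\bullet)}\to Y$. In degree zero it factors through the contractible presheaf $I(U)=\Map_*(\A^1_U/1_U,X)$. So it lands in the sectionwise base point component of $Y$, and yields a pointed map
\[ \gamma:|P^{(\bullet)}|\to B\Omega Y. \]

\emph{Step 4: $L\gamma$ is an equivalence.}
The map $C\to P^{(1)}$ given by $W=\emptyset$ has as its faces the inclusion $C\to P$ and the constant map. It therefore defines a map from the cofiber $P/C$ to $|P^{(\bullet)}|$. Since $LP\simeq*$, the map $P/C\to I/C\simeq\Sigma C$ is an $L$-equivalence.

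Both $P/C\to|C^{(\bullet)}|$ and $P/C\to B\Omega Y$ factor through this last map. The first induces the usual map $\Sigma C\to|C^{(\bullet)}|$. The second induces the adjoint of $C\to\Omega Y$, because the null homotopy involved is the one supplied by \eqref{eq:cof}. By Step 2 and Lemma \ref{lem:scan}, it follows that the composite
\[ LC\xrightarrow{\ \iota\ }\Omega B\Psi\xrightarrow{\ \Omega L\gamma\ }\Omega LB\Omega Y\simeq L\Omega Y \]
is an equivalence, where $\iota$ is the group completion map. On sectionwise $\pi_0$ this composite is a bijective homomorphism to a group. So $\Psi$ is grouplike and $\iota$ is an equivalence. Then $\Omega L\gamma$ is an equivalence. So is $L\gamma$, as its source and target are sectionwise connected.

Thus $\Psi$ is a presheaf of connective $H\Z$-modules, and $B\Psi=\Omega^\infty\Sigma\Psi$. Finally, the composite \eqref{eq:two} is a map of groups and an $L$-equivalence. By Lemma \ref{lem:L}(3) we obtain functorial equivalences $LB\Omega_{\P^1}X\simeq LB\Omega Y\simeq B\Psi$.
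\end{proof}

\section{Frobenius}\label{sec:frob}
From now on $k=\F_p$. Absolute Frobenius is an endomorphism of the identity functor of $\Sm_k$, compatible with products. It extends to endomorphisms $F$ of the identity functors of $\Spc(k)_*$ and $\SH^{S^1}(k)$, compatible with colimits and smash products. It is the identity on $S^n$. Hence, by naturality, $F_X$ induces the identity on $\pi_*X(k)$ for every $X$.

\begin{lem}\label{lem:morel}
Let $\Delta_n:\Gm\to\Gm^{\wedge n}$ be the diagonal.
\begin{enumerate}
\item The group $[\Sigma\Gm,\Sigma\Gm^{\wedge2}]$ has order $p-1$.
\item $\Sigma\Delta_3$ is null.
\item In the group $[\Sigma\Gm,\Sigma\Gm]$ we have $\Sigma F_{\Gm}=p\cdot\id+\tau$ with $(p-1)\tau=0$.
\end{enumerate}
\end{lem}
\begin{proof}
By Morel, $\Sigma\Gm^{\wedge2}\simeq\A^2\setminus0$ has $\ul\pi_1=\ul K_2^{MW}$, and the canonical map from $\Gm^{\wedge2}$ is the symbol $(a,b)\mapsto[a][b]$ \cite[Theorem 7.13]{Mor}. Moreover $\Omega_{\Gm}$ acts on homotopy sheaves by contraction \cite[Theorem 6.13]{Mor}. As $k$ is finite, we get
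\[ [S^1,\Sigma\Gm^{\wedge2}]=K_2^{MW}(k)=0,\qquad[\Sigma\Gm,\Sigma\Gm^{\wedge2}]=(\ul K_2^{MW})_{-1}(k)=K_1^{MW}(k)=k^\times. \]
This proves (1).

Let $\rho:S^0\to\Gm$ pick out $-1$. The relation $[t][t]=[t][-1]$ \cite[Lemma 3.7]{Mor} gives $\Sigma\Delta_2\simeq\Sigma(\id\wedge\rho)$. Therefore $\Sigma\Delta_3=\Sigma(\Delta_2\wedge\id)\circ\Sigma\Delta_2\simeq\Sigma(\id\wedge\rho\wedge\rho)$. This is null because $\Sigma(\rho\wedge\rho)$ is, proving (2).

The fiber sequence $\A^2\setminus0\to\P^1\to B\Gm$ gives an exact sequence $k^\times\to[\Sigma\Gm,\Sigma\Gm]\to\Z$. The classes $\Sigma F_{\Gm}$ and $p\cdot\id$ have the same image in $\Z$, whence (3).
\end{proof}

\begin{lem}\label{lem:frob}
If $E\in\SH^{S^1}(k)(1)$, then $p$ acts invertibly on $E(k)$.
\end{lem}
\begin{proof}
Since $E\mapsto E(k)$ preserves colimits, we may assume that $E=\Sigma^\infty_{S^1}\Gm\wedge V_+$. On $\pi_*E(k)$ we have $1=F_E=(p+\tau)\wedge F_V$. Multiplying by $p-1$ gives $p-1=p(p-1)(\id\wedge F_V)$. So $1-(p-1)(\id\wedge F_V)$ is inverse to $p$.
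\end{proof}

\begin{lem}\label{lem:EM}
Let $A$ be an abelian sheaf such that $A_{(p)}$ is strictly $\A^1$-invariant. For $n\ge1$, the map $K(A,n)(k)\to LK(A,n)(k)$ is an isomorphism on $\F_p$-homology.
\end{lem}
\begin{proof}
Let $L'$ be the exact localization of sheaves of spectra onto the birational ones. By Lemma \ref{lem:L}(3), the $LK(A,n)$ form a sectionwise connective spectrum. It has the universal property of $L'HA$.

Let $E$ be the cofiber of $HA\to L'HA$. Then $E/p$ is the cofiber of $HA/p\to L'(HA/p)$, and $HA/p\simeq HA_{(p)}/p$ lies in $\SH^{S^1}(k)$. Over a perfect field, the objects of $\SH^{S^1}(k)$ killed by birational localization are exactly the $1$-effective ones. This is a consequence of homotopy purity \cite[Lemma 3.1(5)]{BE}. So $p$ is invertible on $E(k)/p$ by Lemma \ref{lem:frob}, which means that $E(k)/p=0$.

The map in question is thus the inclusion of the fiber of a principal fibration over $\Omega^\infty\Sigma^nE(k)$. This base is a connected infinite loop space with uniquely $p$-divisible homotopy groups, hence is $\F_p$-acyclic.
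\end{proof}

\begin{prop}\label{prop:padic}
Let $X\in\Spc(k)_*$ and $G=\Omega_{\P^1}X$. The space $BG(k)$ is nilpotent, and its $p$-localization is simple. The map $BG(k)\to LBG(k)$ is an isomorphism on $\F_p$-homology.
\end{prop}
\begin{proof}
We form $BG$ in sheaves, so that it is the base point component of the motivic space $\Omega_{\Gm}X$. Write $\pi_n$ for its homotopy sheaves.

For $U\in\Sm_k$ we have $G(U)=\Map_*(\Gm,H)$ with $H=\Omega X^{U_+}$, and the multiplication is pointwise. So the Samelson product of $a\in\pi_iG(U)$ and $b\in\pi_jG(U)$ is the composite
\[ S^{i+j}\wedge\Gm\xrightarrow{\Delta_2}S^{i+j}\wedge\Gm^{\wedge2}\xrightarrow{a\wedge b}H\wedge H\to H, \]
the last map being the commutator. Its adjoint factors through $S^{i+j}\wedge\Sigma\Delta_2$. Likewise the adjoint of a triple product factors through a suspension of $\Delta_3$. By Lemma \ref{lem:morel}, all Samelson products are killed by $p-1$ and all triple products vanish.

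Let $\Gamma_1\subset\pi_1$ be the commutator subsheaf. For $n\ge2$ let $\Gamma_n\subset\pi_n$ be generated by the sections $gb-b$ with $g\in\pi_1$. These generators are Samelson products. So for all $n\ge1$, the sheaf $\pi_1$ acts trivially on $\Gamma_n$ and on $\pi_n/\Gamma_n$, and $\Gamma_n$ is killed by $p-1$. Since evaluation at $k$ is a stalk functor, this proves the first sentence. It also shows that $\tau_{\le n}BG\to\tau_{\le n-1}BG$ is a composite of two principal fibrations, with groups $K(\Gamma_n,n)$ and $K(\pi_n/\Gamma_n,n)$; compare \cite[\S3.3]{AFH}.

We check that all these coefficient sheaves satisfy the hypothesis of Lemma \ref{lem:EM}. We have $(\Gamma_n)_{(p)}=0$. For $n\ge2$, the sheaf $(\pi_n/\Gamma_n)_{(p)}=(\pi_n)_{(p)}$ is strictly $\A^1$-invariant. For $n=1$ put $m=(p-1)^2$. Since $p-1$ divides both $m$ and $\binom m2$, the map $g\mapsto g^m$ is an endomorphism of $\pi_1$ which kills $\Gamma_1$. The colimit along this endomorphism is $(\pi_1/\Gamma_1)[1/m]$. Strong $\A^1$-invariance is preserved by filtered colimits. Thus $(\pi_1/\Gamma_1)_{(p)}$ is strongly, hence strictly, $\A^1$-invariant.

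Both $Q\mapsto Q(k)$ and $Q\mapsto LQ(k)$ preserve principal fibrations, by Lemma \ref{lem:L}(3). Our structure groups have connected values, so the local systems in the Serre spectral sequences are trivial. Lemma \ref{lem:EM} and induction show that $Q(k)\to LQ(k)$ is an $\F_p$-homology isomorphism for $Q=\tau_{\le n}BG$. Let $n$ tend to infinity, using Lemma \ref{lem:L}(4).
\end{proof}

The natural transformation $F$ lifts the identity to a functor $\Spc(k)_*\to\mathrm{Fun}(B\NN,\Spc(k)_*)$. Hence every functor of $X$ carries an endomorphism $\phi$ induced by $F_X$, and every natural transformation is $\phi$-equivariant.

\begin{lem}\label{lem:phi}
With $G=\Omega_{\P^1}X$, the endomorphism $\phi$ is multiplication by $p$ on $(\pi_*G(k))_{(p)}$ and on $(\pi_*LG(k))_{(p)}$.
\end{lem}
\begin{proof}
Apply naturality of $F$ to the evaluation map $\Sigma\Gm\wedge G\to X$. This gives $\phi\simeq\psi\circ F_G$ as pointed self-maps of $G$, where $\psi$ is precomposition with $\Sigma F_{\Gm}$. Naturality for $G\to LG$ gives $L(F_G)\simeq F_{LG}$. So $\phi$ and $\psi$ agree on $\pi_*G(k)$ and on $\pi_*LG(k)$.

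By Lemma \ref{lem:morel}(3), $\psi$ is the pointwise product of the $p$-th power map and a map whose pointwise $(p-1)$-st power is trivial. The same holds for $L\psi$, because $L$ preserves finite products.
\end{proof}

\section{Main result}\label{sec:main}
Let $A$ be a pointed space with an endomorphism $\phi$. The reduced rational chains $\tilde C_*(A;\Q)$ form a $\Q[\phi]$-module. Let $\Lambda(A)$ be obtained from it by inverting $\phi-p^j$ for all $j\ge2$.

\begin{lem}\label{lem:weights}
Suppose that $A$ is connected, simple and rational, and that $\phi$ is multiplication by $p$ on $\pi_*A$. Then the Hurewicz map $A\to\Omega^\infty\Lambda(A)$ is an equivalence.
\end{lem}
\begin{proof}
Say that a class has weight $j$ if it is killed by a power of $\phi-p^j$. It suffices to prove the following: $H_*(A;\Q)$ is the sum of its parts of weights $j\ge0$, the part of weight $0$ is $H_0$, and $\pi_*A$ maps isomorphically onto the part of weight $1$. We may assume that $A$ is $n$-truncated, and argue by induction on $n$.

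Let $A'=\tau_{\le n-1}A$. The Serre spectral sequence is $\phi$-equivariant and has
\[ E^2=H_*(A';\Q)\otimes H_*(K(\pi_nA,n);\Q). \]
The second factor is the free graded commutative algebra on $\pi_nA$, and products of length $j$ have weight $j$. By induction $E^2$ has a weight decomposition, with only $E^2_{0,0}$ in weight $0$. Its part of weight $1$ consists of $\pi_iA'\subset E^2_{i,0}$ for $i<n$, and of $\pi_nA=E^2_{0,n}$. There is no room for differentials among these groups. The claim follows.
\end{proof}

\begin{thm}\label{thm:main}
Let $S$ be an $\F_p$-scheme. For $X\in\Spc(S)_*$ the space $B\Map_*(\P^1,X)$ is nilpotent. There are a functor $M:\Spc(S)_*\to\Mod_{H\Z_{(p)}}^{\ge0}$ and a natural equivalence $(B\Map_*(\P^1,X))_{(p)}\simeq\Omega^\infty\Sigma M(X)$.
\end{thm}
\begin{proof}
For $f:S\to\mathrm{Spec}(k)$ we have $\Map_*(\Gm,X)\simeq\Map_*(\Gm,f_*X)$. So it is enough to treat $S=\mathrm{Spec}(k)$, and to define $M$ in general by composing with $f_*$. Nilpotence is part of Proposition \ref{prop:padic}.

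Put $A=(B\Map_*(\P^1,X))_{(p)}$ and $N=\Sigma\Psi(X)(k)_{(p)}$. Theorem \ref{thm:bir} gives a natural map $A\to\Omega^\infty N$ of connected, simple, $p$-local spaces. By Proposition \ref{prop:padic} it is an equivalence after $p$-completion. Comparing the arithmetic squares \cite{DDK} of its source and target, we find that
\[ \begin{CD} A@>>>\Omega^\infty N\\ @VVV@VVV\\ A_\Q@>>>\Omega^\infty N_\Q\end{CD} \]
is cartesian.

By Lemma \ref{lem:phi}, $\phi$ acts as $p$ on the homotopy groups of both lower terms. The bottom map is adjoint to a $\Q[\phi]$-linear map $\tilde C_*(A_\Q;\Q)\to N_\Q$. Since $\phi-p^j$ is invertible on $N_\Q$ for $j\ge2$, this map factors uniquely through $\Lambda(A_\Q)$. By Lemma \ref{lem:weights}, the bottom map is therefore $\Omega^\infty$ of a natural map of $H\Q$-modules $\Lambda(A_\Q)\to N_\Q$.

Define
\[ \Sigma M(X)=N\times_{N_\Q}\Lambda(A_\Q)\in\Mod_{H\Z_{(p)}}. \]
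Then $\Omega^\infty\Sigma M(X)\simeq A$, naturally in $X$. As a pullback of $1$-connective modules, $\Sigma M(X)$ is connective. Its $\pi_0$ vanishes because $A$ is connected. So $M(X)$ is connective.
\end{proof}

\begin{cor}\label{cor:main}
Let $S$ be an $\F_p$-scheme. There is a cocontinuous functor $\lambda:\Mod^{\ge0}_{H\Z_{(p)}}\to\Spc(S)_{*,(p)}$, compatible with base change, such that
\[ \lambda(\tilde C_*(K;\Z_{(p)}))\simeq(\P^1\wedge K)_{(p)} \]
naturally in the pointed space $K$. Its restriction to $\FFree_{\Z_{(p)}}$ gives Theorem \ref{thm:intro}(2).
\end{cor}
\begin{proof}
If $X$ is $p$-local, then the nilpotent space $B\Map_*(\P^1,X)$ has $p$-local homotopy groups. So on $\Spc(S)_{*,(p)}$ we have $\Omega^\infty M\simeq\Map_*(\P^1,-)$. On connective modules, $\Omega^\infty$ is conservative and preserves limits and filtered colimits. Hence the restriction of $M$ is accessible and preserves limits. Let $\lambda$ be its left adjoint. The displayed equivalence and the compatibility with base change follow by passing to left adjoints.
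\end{proof}

\section{Complements}\label{sec:compl}
In \S\ref{sub:stable} we show that our structure stabilizes to Bachmann's. In \S\ref{sub:sharp} we prove Theorem \ref{thm:sharp}.

\subsection{Stabilization}\label{sub:stable}
The infinite loop space of a $p$-local motivic spectrum is $p$-local. Therefore $\Sigma^\infty(-)_{(p)}$ factors through $\Spc(S)_{*,(p)}$.

\begin{prop}\label{prop:stable}
The functor $\Sigma^{-2,-1}\Sigma^\infty\lambda:\FFree_{\Z_{(p)}}\to\SH(S)_{(p)}$ has a canonical symmetric monoidal structure. It is the base change of the functor constructed over $\F_p$ in \cite[Theorem 1.1]{B}.
\end{prop}
\begin{proof}
We may assume that $S=\mathrm{Spec}(k)$. Then $\map(\one,\one)_{(p)}\simeq H\Z_{(p)}$. The $p$-complete form of this fact is contained in \cite{BH}; here is a short argument. By Levine \cite[Theorems 9.0.3 and 10.5.1]{L08} (see also \cite{BE}), the fiber of the map from $\one$ to motivic cohomology has $1$-effective underlying $S^1$-spectrum. Lemma \ref{lem:frob} then gives the claim modulo $p$. Rationally that fiber vanishes \cite[Theorem 16.1.4 and Corollary 16.2.14]{CD}.

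So the finite sums of $\one_{(p)}$ span a symmetric monoidal subcategory equivalent to $\FFree_{\Z_{(p)}}$. Both functors are additive and send $\Z_{(p)}$ to $\one_{(p)}$. Hence both are the inclusion of this subcategory.
\end{proof}

\begin{rmk}
This argument shows that the stable structure over $\F_p$ is unique. We do not claim uniqueness of the unstable structure in Theorem \ref{thm:main}.
\end{rmk}

\subsection{Sharpness}\label{sub:sharp}
Let $\alpha$ be a generator of the $p$-primary part of the topological stable stem in degree $2p-3$.

\begin{prop}\label{prop:Pp}
Let $q\ge1$ and $T=(\P^p)^{\wedge q}$. Then $\alpha$ acts nontrivially on $\Sigma^\infty_{S^1}T_{(p)}\in\SH^{S^1}(k)$.
\end{prop}
\begin{proof}
Let $\mathbf K$ denote algebraic $K$-theory. By Quillen \cite{Qui}, $\mathbf K(k)_{(p)}\simeq H\Z_{(p)}$. So $R=\mathbf K_{(p)}\otimes_{\mathbf K(k)_{(p)}}H\F_p$ is an $\A^1$-invariant sheaf of $\mathcal E_\infty$-$H\F_p$-algebras on $\Sm_k$. Extend it to motivic spaces by taking limits, and write $\tilde R_*$ for its reduced homotopy groups. By the projective bundle formula,
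\[ \pi_0R((\P^p)^{\times q})=\F_p[x_1,\dots,x_q]/(x_1^{p+1},\dots,x_q^{p+1}). \]
Thus $x=x_1\cdots x_q\in\tilde R_0(T)$ satisfies $x^p\ne0$.

We use the Dyer--Lashof operations $Q^s$, $s\in\Z$, of $\mathcal E_\infty$-$H\F_p$-algebras \cite[\S III.1]{BMMS}. They are natural and additive, and satisfy the Cartan formula. For $s<0$ they vanish on classes of nonnegative degree, and in degree zero $Q^0$ is the $p$-th power. Put $Q=Q^{-1}$ if $p$ is odd and $Q=Q^{-2}$ if $p=2$. On the cohomology of a space, $Q$ is $\pm P^1$, respectively $\mathrm{Sq}^2$.

Suppose that $\alpha$ acts trivially. Since $\alpha$ has order $p$, it then acts trivially before localization. Let $J=S^m\cup_\alpha e^{m+2p-2}$. By compactness, for large even $m$ the inclusion $S^m\wedge T\to J\wedge T$ has a retraction $r$ in $\Spc(k)_*$.

Let $e$ generate $\tilde H^m(S^m;\F_p)$. Since $Q$ detects $\alpha$, the group $\tilde H^*(J;\F_p)$ has a basis $e_0,e_1$ such that $e_0$ restricts to $e$ and $Qe_0=e_1$. We have $\tilde R_*(J\wedge T)=\tilde H^{-*}(J;\F_p)\otimes\tilde R_*(T)$, so
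\[ r^*(e\otimes x)=e_0\otimes x+e_1\otimes y\quad\text{for some }y\in\tilde R_{2p-2}(T). \]
The Cartan formula gives $Q(e\otimes x)=e\otimes Qx=0$ and $Q(e_1\otimes y)=e_1\otimes Qy=0$. But it also gives $Q(e_0\otimes x)=e_1\otimes x^p\ne0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(1) If $a,b\ge1$, apply Theorem \ref{thm:main} to $\Omega^{a-1}\Omega_{\Gm}^{b-1}X$.

If $b=0$, take the birational presheaf $X(U)=(S^{a+3}_{(p)})^{\pi_0U}$. The mapping space is $\Omega^aS^{a+3}_{(p)}$, and composition with $\alpha$ is nonzero on its bottom class.

If $a=0$ and $b\ge1$, take $X=\ul K_b^M\vee\ul K_b^M\subset\ul K_b^M\times\ul K_b^M$. A subsheaf of an $\A^1$-invariant sheaf of sets is $\A^1$-invariant, and $\Omega X=*$. So $X$ is a $p$-local motivic space. Suppose that $\Map_*(\Gm^{\wedge b},-)$ has a natural unital multiplication. Multiply the symbol maps into the two wedge summands. The result is a map $\Gm^{\wedge b}\to X$ both of whose projections are the symbol map. This is impossible, since $\{t_1,\dots,t_b\}\ne0$ over $k(t_1,\dots,t_b)$.

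(2) With $T$ as in Proposition \ref{prop:Pp}, take $X=\Omega^\infty_{S^1}\Sigma^{n+3}\Sigma^\infty_{S^1}T_{(p)}$. The identity defines a class in $\pi_3\Map_*(S^n\wedge T,X)$ whose composite with $\alpha$ is nonzero. So this space does not underlie an $H\Z$-module. For the second assertion, $\Sigma^\infty_{S^1}T_{(p)}$ is $q$-effective, whereas $\alpha$ acts trivially on every object of an $H\Z$-linear category.

(3) Choose $f:\mathrm{Spec}(\kappa)\to S$ with $\kappa$ algebraically closed of characteristic $\ne p$, and let $X=\Omega^\infty f_*\mathrm{KGL}_{(p)}$. For every $q$, the base point component of the mapping space is $BGL(\kappa)^+_{(p)}$. Its $p$-completion is $BU^\wedge_p$ \cite{Qui,Sus83,Sus84}. If it underlay an $H\Z$-module, then $K(\Z_p,4)$ would be a retract of $BU_p^\wedge$. But the former has $\F_p$-cohomology in odd degrees and the latter does not.
\end{proof}

\end{document}
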